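# Strong approximation of uniform quadrangulations by the Brownian map and the Brownian plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an almost sure invariance principle for the graph distance in the uniform infinite planar quadrangulation. This random graph can be coupled with the Brownian plane, preserving volumes, so that for all pairs of vertices within distance $R$ of the root, their distance $d$ differs from that of the corresponding points by $O((\log R)^c(1+d)^\beta)$, where $\beta<1$. The same holds for a uniform quadrangulation with $n$ faces and the Brownian map. In particular, the convergence to the Brownian map takes place at a polynomial rate. The proof combines a Komlós–Major–Tusnády coupling for labeled trees with a renormalization inequality along a geodesic.

## 1. Introduction

This article shows that a large random quadrangulation and its continuous limit can be built on one probability space so that they agree to first order everywhere, and on every scale above a power of a logarithm. A quadrangulation is a connected graph embedded in the sphere, up to orientation-preserving homeomorphisms, in which every face has degree four. It is rooted if an oriented edge is distinguished. Let $Q_n$ be uniform among rooted quadrangulations with $n$ faces. After the work of Angel and Schramm [2] on triangulations, Chassaing and Durhuus [3] and Krikun [9] constructed its local limit, the uniform infinite quadrangulation $Q_\infty$.

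Le Gall and Ménard [14] found the scaling limit of the distances from the root of $Q_\infty$ and of the volume of large balls. They suggested that the limit of the underlying labeled tree should give access to much more of the geometry. Distances between arbitrary vertices are harder, because labels only record distances to a single vertex. Le Gall [13] and Miermont [17] overcame this difficulty and proved that $n^{-1/4}Q_n$ converges in distribution to a multiple of the Brownian map. Curien and Le Gall [5] deduced that the scaling limit of $Q_\infty$ is the Brownian plane. Many other families of maps have since been treated, see [21] and its references.

These results are analogues of Donsker's theorem. They concern one scale at a time, they say nothing about vertices of $Q_n$ at distance $o(n^{1/4})$, and to our knowledge no rate of convergence was known. Here we prove a strong approximation theorem.

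Both $Q_\infty$ and the Brownian plane are parametrized by the real line, in such a way that volume is proportional to Lebesgue measure. Write $d(s,t)$ and $D(s,t)$ for the distances between the points with parameters $s$ and $t$ in the two spaces. Theorem 6 provides constants $\beta<1$ and $c<\infty$, a coupling, and an almost surely finite variable $\xi$, such that

$$|d(s,t)-D(s,t)|\le \xi\,(\log R)^c\,\big(1+d(s,t)\wedge D(s,t)\big)^\beta \tag{1}$$

for every $R\ge2$ and all pairs of points within distance $R$ of the root. Theorem 5 is the same statement for $Q_n$, with $\log n$ in place of $\log R$. It implies that the Gromov–Hausdorff–Prokhorov distance between the rescaled $Q_n$ and the Brownian map can be made $O(n^{-\delta})$ for some $\delta>0$ (Corollary 1). For distances to the distinguished vertex, the error before rescaling is only $O((\log n)^2)$. By [19], one can also read (1) as a comparison of $Q_\infty$ with $\sqrt{8/3}$-Liouville quantum gravity.

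The proof has two parts. We first couple the labeled trees with a polylogarithmic error. A path made of $k$ pieces of geodesics towards the distinguished point can then be copied from one space to the other, with an error of $k$ times a power of the logarithm. We then show that any two points at distance $d$ are joined by an optimal or nearly optimal path for which $k$ is at most about $d^\beta$.

The idea of cutting a geodesic into such pieces is that of Le Gall [13] and Miermont [17], who carried it out for a typical geodesic of the limiting space. We need an estimate for all pairs of vertices, down to the lattice scale. We obtain it by cutting each side of a geodesic into independent slabs. A second moment inequality then turns a single event of positive probability into a polynomial bound.

Strong approximation of random walks was first applied to planar maps by Gwynne, Holden and Sun [7]. They compared several other models with mated-CRT maps, up to polylogarithmic *factors* in the distances. Our branching process argument in Section 4.2 is close in spirit to [9] and to the study of cut points of geodesics in [6]. Our method does not give the best exponent $\beta$.

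Section 2 collects definitions and known results. Section 3 constructs the coupling of labeled trees. Section 4, the main part of the work, deals with geodesics. Section 5 compares distances and volumes.

*Notation.* The letter $K$ denotes finite constants that may change from line to line. A statement depending on $n\ge 2$ holds *with high probability* if, for every $A>0$, its constants can be chosen so that it fails with probability at most $Kn^{-A}$. In such statements $\Lambda$ denotes a quantity $K(\log n)^c$, where $c$ does not depend on $A$. It may also change from line to line.

## 2. Preliminaries

### 2.1. Codings and chains

Let $\mathbb T$ be the real line or a circle $\mathbb R/\sigma\mathbb Z$. In the second case $\sigma$ is called the duration, and functions on $\mathbb T$ are viewed as periodic functions. Two times $s,t$ determine two arcs, namely $[s,t]$ and the closure $[s,t]'$ of its complement. For a continuous function $f$ on $\mathbb T$, set

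$$d_f(s,t)=f(s)+f(t)-2\max\Big(\inf_{[s,t]}f,\ \inf_{[s,t]'}f\Big).\tag{2}$$

A *coding* is a pair $(h,z)$ of continuous functions such that $z(s)=z(t)$ whenever $d_h(s,t)=0$. A *chain* with $k$ *links* from $s$ to $t$ is a sequence of pairs of times $(s_1,t_1),\dots,(s_k,t_k)$ such that

$$d_h(s,s_1)=d_h(t_1,s_2)=\dots=d_h(t_k,t)=0 .$$

Its *cost* is $\sum_j d_z(s_j,t_j)$.

### 2.2. Labeled trees and Schaeffer's correspondence

A labeled tree $\theta$ is a rooted plane tree with integer labels on its vertices, such that the root has label $0$ and the labels of neighbors differ by at most $1$. Suppose that it has $|\theta|=n$ edges. Let $(v_i)_{i\in\mathbb Z}$ be the $2n$-periodic sequence of vertices met along the contour, $v_0$ being the root. Let $C(i)$ and $V(i)$ be the height and the label of $v_i$, interpolated linearly. Then $(C,V)$ is a coding and $d_C$ is the distance in the tree. Chains for $(C,V)$ always use integer times. We put $M=-\min V$.

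For $i<t<i+1$, let $\langle t\rangle$ be the higher of $v_i$ and $v_{i+1}$, and let $\langle i\rangle=v_i$. Under $t\mapsto\langle t\rangle$, each vertex other than $v_0$ has a preimage of Lebesgue measure $2$.

Let $\mathbf P$ be the law of the Galton–Watson tree with geometric offspring distribution of parameter $1/2$, with independent label increments uniform on $\{-1,0,1\}$. Then $\mathbf P_n=\mathbf P(\cdot\mid|\theta|=n)$ is uniform, and (see [3] or [14, Section 2.3])

$$\mathbf P(|\theta|=n)\sim\frac{n^{-3/2}}{2\sqrt\pi},\qquad \mathbf P(M\ge r)=\frac{2}{(r+1)(r+2)}.\tag{3}$$

The *successor* of a time $i$ is the first $j>i$ with $V(j)=V(i)-1$. From each time $i$ modulo $2n$, draw an edge joining $v_i$ to $v_j$. If there is no successor, join $v_i$ to an extra vertex $v_*$ with label $-M-1$. These edges form a quadrangulation $Q$, rooted at the edge drawn from time $0$. Together with an orientation of that edge, this gives a bijection onto rooted quadrangulations with $n$ faces and a distinguished vertex (see [4, 6]). Under $\mathbf P_n$ we obtain $Q_n$, and $v_*$ is uniform among its $n+2$ vertices.

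The graph distance of $Q$ satisfies

$$d_{gr}(v_i,v_*)=V(i)+M+1.\tag{4}$$

Iterating the successor from $i$ gives a geodesic to $v_*$, called the *simple geodesic* from $i$. Following two simple geodesics until they merge gives the first of the bounds

$$d_{gr}(v_i,v_j)\le d_V(i,j)+2,\qquad d_{gr}(v_i,v_j)\le 3\,d_C(i,j).\tag{5}$$

The second follows by applying the first to the edges of the tree.

### 2.3. The uniform infinite quadrangulation

Take an infinite spine, attach an independent Galton–Watson tree on each side of each of its vertices, and label the result as above. The contour is now indexed by $\mathbb Z$, with positive times on one side of the spine and negative times on the other. On each side the height function has the form $X-2\underline X$, where $X$ is a simple random walk and $\underline X$ is its running minimum.

Every time has a successor, and the preceding construction produces $Q_\infty$ [6]. The bounds (5) and the property of $\langle t\rangle$ remain valid.

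### 2.4. The Brownian map and the Brownian plane

Let $\zeta$ be either a Brownian excursion of duration $\sigma$, or the process on $\mathbb R$ formed by two independent three-dimensional Bessel processes started at $0$. Given $\zeta$, let $Z$ be the continuous centered Gaussian process with $Z_0=0$ and
$$E[(Z_s-Z_t)^2\mid\zeta]=\tfrac23\, d_\zeta(s,t).$$
We call $(\zeta,Z)$ a Brownian coding. Let $D(s,t)$ be the infimum of the costs of chains from $s$ to $t$, and let $\mathbf p$ be the projection onto $\mathbb T/\{D=0\}$. The measure $\mathrm{Vol}$ is the image of one half of Lebesgue measure.

For $\sigma=2n$, this space is the standard Brownian map with distances multiplied by $(8n/9)^{1/4}$, and its volume is $n$. For $\mathbb T=\mathbb R$, it is the Brownian plane [5], with a particular normalization.

The variables $d_\zeta(s,t)/|t-s|^{1/2}$ have uniformly Gaussian tails. Kolmogorov's chaining argument thus gives, for every interval $I$ and uniformly in $\sigma$,

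$$P\Big[\sup_{s,t\in I}d_\zeta(s,t)>x|I|^{1/2}\Big]+P\Big[\sup_{s,t\in I}|Z_s-Z_t|>x|I|^{1/4}\Big]\le Ke^{-x/K}.\tag{6}$$

**Theorem 1** ([13, 17]). *Fix $\sigma>0$. Under $\mathbf P_n$, multiply times by $\sigma/2n$, heights by $(\sigma/2n)^{1/2}$, and labels and distances by $(\sigma/2n)^{1/4}$. Then $C$, $V$ and $(s,t)\mapsto d_{gr}(\langle s\rangle,\langle t\rangle)$ converge jointly in distribution, for the uniform topology, to $\zeta$, $Z$ and $D$ with duration $\sigma$.*

Let $x_*$ be the image of the time at which $Z$ is minimal. Points sampled independently from the normalized volume are called *typical*. A convenient summary of the properties in (b) and (c) below can be found in [1].

**Theorem 2.** *The Brownian map has the following properties almost surely.*

(a) ([11, 15]) *$D(s,t)=0$ if and only if $d_\zeta(s,t)=0$ or $d_Z(s,t)=0$. If $d_Z(s,t)=0$ for some $t\ne s$, then $d_\zeta(s,t')>0$ for all $t'\ne s$.*

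(b) ([11, 12]) *$D(\mathbf p(t),x_*)=Z_t-\min Z$. Marking the space at $\mathbf p(0)$ and $x_*$ gives the same law as marking it at two typical points.*

(c) ([12]) *Two typical points are joined by a unique geodesic. If $o$ is typical, every interior point of a geodesic ending at $o$ is joined to $o$ by a unique geodesic.*

(d) ([17]) *Let $\Gamma$ be the geodesic between two typical points and let $o$ be a third typical point. The set of $z\in\Gamma$ such that every geodesic from $z$ to $o$ meets $\Gamma$ only at $z$ has Hausdorff dimension less than $1$.*

(e) ([18]) *If geodesics $\eta_k$ converge uniformly to a nonconstant geodesic $\eta$, then for large $k$ they coincide with $\eta$ outside any given neighborhood of its endpoints. Any two points are joined by at most nine geodesics.*

Properties (d) and (e) are used only in Lemma 4.

### 2.5. Strong approximation of random walks

Let $S$ be a linearly interpolated random walk with bounded centered steps. By [8], it can be coupled with a Brownian motion $B$ of the same variance so that, for all $N\ge2$ and $x\geq 0$,

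$$P\Big[\sup_{[0,N]}|S-B|>K\log N+x\Big]\le Ke^{-x/K}.\tag{7}$$

Likewise, a simple random walk bridge and a Brownian bridge of duration $2n$ can be coupled so that they differ by at most $K\log n$ with high probability [10].

## 3. Strong approximation of labeled trees

**Theorem 3.** (i) *The coding $(C,V)$ under $\mathbf P_n$ can be coupled with the Brownian coding of duration $2n$ so that, with high probability,*
$$\sup|d_C-d_\zeta|\le K\log n,\qquad \sup|V-Z|\le K(\log n)^2 .$$
(ii) *The two infinite codings can be coupled so that, almost surely as $N\to\infty$,*
$$\sup_{[-N,N]^2}|d_C-d_\zeta|=O(\log N),\qquad \sup_{[-N,N]}|V-Z|=O((\log N)^2).$$

We first treat labels on two given trees. Let $h,g:\mathbb R_+\to\mathbb R_+$ be continuous and vanish at $0$. Assume that $h$ is the linear interpolation of an integer sequence with steps in $\{-1,0,1\}$. In the tree coded by $h$, the ancestral lines of $s$ and $t$ separate at height $m_h(s,t)=\min_{[s,t]}h$, and similarly for $g$.

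Let $(S^t,B^t)$, $t=1,2,\dots$, be independent pairs satisfying (7), where the steps of $S^t$ are uniform on $\{-1,0,1\}$. Put $\kappa_N=\max_{t\le N}\sup_{[0,2N]}|S^t-B^t|$.

**Lemma 1.** *From these pairs one can construct labels $(V_t)_{t\in\mathbb N}$ with independent uniform increments on the tree coded by $h$, and Brownian labels $(Z_t)_{t\in\mathbb N}$ on the tree coded by $g$, with the following property. If $N$ is a power of two and $a=\sup_{[0,N]}|h-g|\le N$, then*
$$\max_{t\le N}|V_t-Z_t|\le(2\log_2N+1)(5a+\kappa_N).$$

*Proof.* List the integers as $0,1,2,4,3,8,6,5,7,16,\dots$ Here each power of two is followed by the integers between it and the previous power, in decreasing order of dyadic valuation. The *parents* of $t\ge1$ are its nearest neighbors, on each side, among the integers listed before it. A power of two has only one parent. Starting from $t\le N$, any sequence of successive parents stays in $[0,N]$ and reaches $0$ within $2\log_2N+1$ steps.

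In the tree coded by $h$, the ancestral line of $t$ leaves the union of the earlier lines at height $m=\max_p m_h(p,t)$, the maximum being over the parents of $t$. Use $S^t$ for the label increments on this new branch. In the tree coded by $g$, define $m'$ in the same way and use $B^t$. Both labelings have the required law.

Let $W_t(y)$ and $W'_t(y)$ be the labels at height $y$ on the two ancestral lines of $t$, extended as constants beyond their tips. The function $W_t$ is $1$-Lipschitz. Put $\epsilon_t=\sup|W_t-W'_t|$, and let $p$ be a parent with $m_g(p,t)=m'$.

On $[0,m']$ we have $W'_t=W'_p$. Also $W_t=W_p$ up to height $m_h(p,t)\ge m'-a$. Hence $|W_t-W'_t|\le\epsilon_p+2a$ on $[0,m']$. For $y>m'$, put $y'=(y\wedge g(t))-m'$. Since $|m-m'|\le a$ and $|h(t)-g(t)|\le a$,
$$W'_t(y)-W'_t(m')=B^t(y'),\qquad |W_t(y)-W_t(m')-S^t(y')|\le3a .$$
Therefore $\epsilon_t\le\epsilon_p+5a+\kappa_N$, and the lemma follows by iteration. ∎

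*Proof of Theorem 3.* (i) For a bridge $x$ of duration $2n$, put $\Psi(x)(t)=d_x(0,t)$. The map $\Psi$ is $3$-Lipschitz for the uniform norm.

A plane tree with a marked vertex $w$ defines the bridge $x(i)=\mathrm{dist}(v_i,w)-\mathrm{dist}(v_0,w)$. Then $\Psi(x)$ is the height function of the tree, and $w$ is visited when $x$ is minimal. Since there are $\binom{2n}n$ marked trees, this is a bijection. So $\Psi$ sends the random walk bridge to $C$. By passage to the limit, it sends the Brownian bridge to $\zeta$.

Coupling the bridges gives $\sup|C-\zeta|\le K\log n$ with high probability. Now apply Lemma 1 to these two functions, extended by zero after time $2n$, and bound $\kappa_N$ by (7). Sample $Z$ at non-integer times from its conditional law, and control these times by (6).

(ii) On each side, couple $X$ with a Brownian motion $B$ as in (7). By Pitman's theorem [20], $\zeta=B-2\underline B$ is a three-dimensional Bessel process whose future infimum is $-\underline B$. The future infimum of $C$ is $-\underline X$. This gives the bound on $d_C-d_\zeta$.

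Couple the labels along the two spines by (7). The label at time $t$ is the sum of two terms: the spine label at height $-\underline X_t$ (respectively $-\underline B_t$), and a label on the tree coded by $X-\underline X$ (respectively $B-\underline B$). The first terms differ by $O(\log N)$. Couple the second terms by Lemma 1, independently on the two sides. We conclude by (6) and the Borel–Cantelli lemma along powers of two. ∎

## 4. Geodesics in large quadrangulations

This section shows that distances are realized by chains with few links.

**Theorem 4.** *There is $\beta\in(0,1)$ such that each of the following holds with high probability.*

(i) *Under $\mathbf P_n$, any two integer times $i,j$ are joined by a chain with cost at most $d_{gr}(v_i,v_j)$ and at most $\Lambda(1+d_{gr}(v_i,v_j))^\beta$ links.*

(ii) *In a Brownian coding of duration $\sigma\in[2n,2n+2]$, any two times $s,t$ are joined by a chain with cost at most $D(s,t)+\Lambda(1+D(s,t))^\beta$ and at most $\Lambda(1+D(s,t))^\beta$ links. Moreover $D\le\Lambda(1+d_\zeta)$.*

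To study a geodesic, we encode the quadrangulation with one end of that geodesic as distinguished vertex. The original distinguished vertex becomes an arbitrary vertex, which we call $o$.

### 4.1. Slabs along a geodesic

Fix a labeled tree $\theta$ with $n$ edges, and its quadrangulation $Q$. For $0\le r\le M$, put
$$T_r=\min\{i\ge0:V(i)=-r\},\qquad T'_r=\max\{i\le0:V(i)=-r\}.$$
The simple geodesic from time $0$ is given by $\gamma(r)=v_{T_r}$ and $\gamma(M+1)=v_*$.

A *window* is an integer interval $[a,b]$ with $1\le a<b\le M$. Put $I^+=[0,T_b)$ and $I^-=(T'_b,0)$. The *slab* $G^\pm[a,b]$ is the graph formed by the path $\gamma[a,b]$ and by the edges drawn from the times $i\in I^\pm$ with $V(i)\le-a$. Such an edge ends at a time of $I^\pm$ or at some $T_r$ with $a<r\le b$. In $G^-$ we keep the vertices $v_i$, $i<0$, distinct from those of the path, even if they coincide in $Q$. Distances in a slab are at least those in $Q$.

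A vertex $v_i$, $i\in I^\pm$, of a slab is *outer* if its label is $-a$, or if it is also visited at a time outside $I^\pm$ (modulo $2n$). A vertex that is neither outer nor on the path is *inner*.

An edge ending at a time $j\in(T'_b,T_b)$ with $V(j)<-a$ is drawn from a time $i\in(T'_b,j)$ with $V(i)\le-a$. Moreover, $i<0<j$ forces $j$ to be one of the $T_r$. This yields two facts.

**(S1)** An inner vertex does not lie on $\gamma$ in $Q$, and all its edges in $Q$ belong to the slab.

**(S2)** If $a<r<b$ and $\gamma(r)$ is not outer in $G^+$, then each edge of $Q$ at $\gamma(r)$ is an edge at $\gamma(r)$ in one of the two slabs.

We call $r\in[a,b)$ a *$\pm$star* of $[a,b]$ if $r=a$, or if some geodesic of $G^\pm[a,b]$ starts at $\gamma(r)$, never returns to the path, and ends at an outer vertex. Length zero is allowed.

**Lemma 2.** (i) *If $[a',b']\subset[a,b]$, every $\pm$star of $[a,b]$ lying in $[a',b')$ is a $\pm$star of $[a',b']$.*

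(ii) *Let $r\in[a,b)$. Suppose that a geodesic of $Q$ starts at $\gamma(r)$, has no interior vertex on $\gamma$, and ends at a vertex whose label is outside $[-b,-a]$. Then $r$ is a $+$star or a $-$star of $[a,b]$.*

*Proof.* In (ii), we may assume that $r>a$ and that $\gamma(r)$ is not outer. By (S2) the geodesic enters one of the slabs, and by (S1) it remains there while it visits inner vertices. Its last vertex is not in the slab, so it meets an outer vertex. Up to that point it is a geodesic of the slab.

For (i), apply the same argument to a geodesic of the larger slab. An outer vertex of the larger slab is either outer in the smaller one or absent from it. ∎

An *$r$-root* is a vertex with label $-r$ and no strict ancestor with that label. The subtree that it generates is an *$r$-tree*. Every vertex with label at most $-r$ lies in an $r$-tree. Under $\mathbf P$, given the tree with the strict descendants of the $r$-roots removed, the $r$-trees are independent with law $\mathbf P$, up to a shift of labels.

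To define slabs for every $b$, we complete $\theta$ by an infinite sequence of independent trees with law $\mathbf P$. Their contours are placed after that of $\theta$ for the sign $+$, and before it for the sign $-$. In the second case, a time with no negative successor is joined to the vertex of the path with the appropriate label. The slabs with $b\le M$ are unchanged, and Lemma 2(i) remains valid.

**Lemma 3.** *Fix a sign. Under $\mathbf P$, the law of $G^\pm[a,b]$, with its path and its outer vertices, depends only on $b-a$. Slabs of windows with disjoint interiors are independent. If an event $E$ is determined by the slabs of windows in $[a,\infty)$, then*
$$\mathbf P(E\cap\{M\ge a\})=\mathbf P(E)\,\mathbf P(M\ge a).\tag{8}$$

*Proof.* Let $\mathcal F_a$ be generated by the forest with the strict descendants of the $a$-roots removed. The slab is a function of the infinite sequence of $a$-trees, and this function depends only on $b-a$. The sequence is independent of $\mathcal F_a$, and $\{M\ge a\}\in\mathcal F_a$.

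The slab is also $\mathcal F_b$-measurable. Indeed, no $b$-tree is visited during $I^\pm$, and a vertex visited both during and outside $I^\pm$ is an ancestor of the first, respectively last, $b$-root. ∎

### 4.2. An interval without stars

**Proposition 1.** *There are integers $q>j\ge1$ and $w_0$, and a constant $c_0>0$, with the following property. For each sign, each $a\ge1$ and each $w\ge w_0$, the interval $[a+jw,a+(j+1)w)$ contains no $\pm$star of $[a,a+qw]$ with probability at least $c_0$.*

The proof requires two lemmas. Let $\mathbf P^L=\mathbf P(\cdot\mid L^4\le|\theta|\le2L^4)$. Divide times by $L^4$, heights by $L^2$, and labels and distances by $L$. By (3) and Theorem 1, the limit as $L\to\infty$ is a Brownian coding with a random duration in $[2,4]$.

In this limit put $\Delta=-\min Z$. Let $\tau_r$ and $\tau'_r$ be the first nonnegative time and the last nonpositive time at which $Z=-r$. Then $\Gamma(r)=\mathbf p(\tau_r)=\mathbf p(\tau'_r)$, $0\le r\le\Delta$, is the unique geodesic from $\mathbf p(0)$ to $x_*$.

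**Lemma 4.** *Almost surely, Lebesgue almost every $r\in(0,\Delta)$ has the following properties.*

(i) *The number $-r$ is not a local minimum value of $Z$. We have $\mathbf p^{-1}(\Gamma(r))=\{\tau_r,\tau'_r\}$ and $d_\zeta(\tau_r,\tau'_r)>0$.*

(ii) *Every geodesic starting at $\Gamma(r)$ runs along $\Gamma$ for a positive time.*

*Proof.* There are only countably many local minimum values. For any other value, $\tau'_r$ is the only time $t\ne\tau_r$ with $d_Z(\tau_r,t)=0$. So (i) follows from Theorem 2(a).

Let $o$ be a typical point. Let $O$ be the union of the open intervals on which $\Gamma$ is part of a geodesic to $o$. By Theorem 2(d), almost every $r$ is an endpoint of such an interval. It thus belongs to $O$, or is one of the countably many endpoints of components of $O$. For $r\in O$, Theorem 2(c) shows that the geodesic from $\Gamma(r)$ to $o$ is unique and starts along $\Gamma$. For almost every $r$, this holds for all points of a dense sequence of typical points.

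Fix such an $r$ and a point $z\ne\Gamma(r)$. Approximate $z$ by points of that sequence. Along a subsequence, the geodesics to them from $\Gamma(r)$ converge to a geodesic ending at $z$. By Theorem 2(e), the limit meets one of them at an interior point, and by uniqueness it agrees with it up to that point. Hence *some* geodesic from $\Gamma(r)$ to $z$ starts along $\Gamma$.

Suppose that a geodesic $\eta$ from $\Gamma(r)$ does not start along $\Gamma$. By uniqueness of $\Gamma$, it never returns to $\Gamma$. For each $t>0$, replace $\eta[0,t]$ by a geodesic that starts along $\Gamma$. Letting $t$ decrease to $0$ produces infinitely many geodesics with the same endpoints, contrary to Theorem 2(e). ∎

By Fubini's theorem, we can fix a countable dense set $\mathcal R\subset(0,\infty)$ such that, almost surely, every element of $\mathcal R\cap(0,\Delta)$ has these two properties.

We must also know that discrete geodesics with the same limit actually meet. Given vertices $x,y$ and real numbers $0<a<a'$ and $\delta>0$, put
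$$W=\{w:\ d_{gr}(w,y)=d_{gr}(x,y)-\lfloor aL\rfloor,\ \ d_{gr}(x,w)\le(a+\delta)L\}.$$
We say that $(x,y)$ is *$(a,a',\delta)$-pinched* if $d_{gr}(x,y)\le a'L+1$, or if some vertex $z$ with $d_{gr}(z,y)\ge d_{gr}(x,y)-a'L$ lies on every geodesic from a vertex of $W$ to $y$.

**Lemma 5.** *For $a\in\mathcal R$ and $a'>a$,*
$$\lim_{\delta\to0}\ \liminf_{L\to\infty}\ \mathbf P^L\big[(v_0,v_*)\text{ and }(v_*,v_0)\text{ are }(a,a',\delta)\text{-pinched}\big]=1 .$$

*Proof.* Consider first $(v_0,v_*)$, on the event $\{M>a'L\}$. Put $r_0=\lfloor aL\rfloor$ and $k=\lceil\epsilon L^2\rceil$, where $\epsilon>0$. By (3), the restriction of $\mathbf P^L$ to this event is at most $K\,\mathbf P(\cdot\mid M\ge r_0)$. In this proof, $K$ may depend on $a$ and $a'$.

Let $\mathcal Y_{r_0}$ consist of the first $k$ and the last $k$ of the $r_0$-trees, or of all of them if there are at most $2k$. These trees are consecutive in cyclic order. Define $\mathcal Y_{r+1}$ as the family of $(r+1)$-trees contained in trees of $\mathcal Y_r$, together with the next $(r+1)$-tree in cyclic order.

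An edge drawn from a vertex with label $-r$ in a tree of $\mathcal Y_r$ ends in a tree of $\mathcal Y_{r+1}$. If the trees of $\mathcal Y_r$ contain no $(r+1)$-tree, all these edges end at a single vertex, the root of the added tree. It therefore suffices to check two points.

*Such a level $r$ occurs before $a'L-1$.* The process $\#\mathcal Y_r$ is dominated by a Galton–Watson process with $2k$ ancestors and one immigrant per generation. By (3), a family survives $i$ generations with probability $2/((i+1)(i+2))$. The initial families thus die out within $(a'-a)L/2$ generations, except with probability $K\epsilon$. The number of strict descendants of immigrants is a Markov chain, which at any given time vanishes with probability at least
$$\prod_{i\ge1}\Big(1-\frac2{(i+1)(i+2)}\Big)=\frac13 .$$
The state $0$ is therefore positive recurrent. It is visited during the remaining generations with probability tending to $1$.

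*The set $W$ lies in the trees of $\mathcal Y_{r_0}$.* We may assume that there are more than $2k$ of the $r_0$-trees. By (3), one of the first $k$ and one of the last $k$ have more than $\eta L^4$ edges, except with probability at most $K\exp(-\epsilon\eta^{-1/2}/K)$. In that case, every vertex with label $-r_0$ visited within time $\eta L^4$ of $T_{r_0}$ or $T'_{r_0}$ lies in a tree of $\mathcal Y_{r_0}$.

As $L\to\infty$ and then $\delta\to0$, the set $W$ shrinks to $\Gamma(a)$, because $\Gamma$ is unique. By Lemma 4(i), its visiting times approach $\tau_a$ and $\tau'_a$, which are the limits of the rescaled $T_{r_0}$ and $T'_{r_0}$. Letting $\eta$ and then $\epsilon$ tend to $0$ proves the assertion for $(v_0,v_*)$.

Finally, given $n$, the probability that $(Q,v_0,v_*)$ equals a given unrooted quadrangulation marked at distinct vertices $x,y$ is proportional to $\deg(x)/|\mathrm{Aut}|$. Here $\mathrm{Aut}$ is the automorphism group of the marked quadrangulation, and $\deg(x)\ge1$ counts the edges leading from $x$ closer to $y$. This number is the degree of the root of $\theta$, which is tight. On $\{\deg(x)\le i\}$, the probability of $(Q,x,y)$ is at most $i$ times that of $(Q,y,x)$. The assertion for $(v_*,v_0)$ follows. ∎

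*Proof of Proposition 1.* Fix $r\in\mathcal R$ with $P(\Delta>2r)>0$, and consider the window $[\lfloor rL/2\rfloor,\lfloor2rL\rfloor]$. If $M\ge2rL$, let $\epsilon_LL$ be the distance from $rL$ to the nearest star of either sign. Otherwise put $\epsilon_L=1$. We claim that $1/\epsilon_L$ is tight under $\mathbf P^L$ as $L\to\infty$.

By Lemma 5 and the Skorokhod representation theorem, every sequence of values of $L$ has a subsequence along which we may assume the following almost surely. The rescaled codings and distances converge. For all $a<a'$ in $\mathcal R$, there is $\delta>0$ such that both pairs are $(a,a',\delta)$-pinched for large $L$. It suffices to show that $\liminf\epsilon_L>0$. Suppose instead that, along a further subsequence, there are stars $r_L$ with $r_L/L\to r$.

Outer vertices cannot converge to $\Gamma(r)$. This is clear for those with label $-\lfloor rL/2\rfloor$. The others are visited both during and outside $I^\pm$. If they converged to $\Gamma(r)$, these two visiting times would converge to $\tau_r$ and $\tau'_r$, in some order. This would give $d_\zeta(\tau_r,\tau'_r)=0$, contrary to Lemma 4(i). So for some $\eta>0$, no outer vertex lies within distance $2\eta L$ of $\gamma(r_L)$ in $Q$.

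Let $\pi_L$ consist of the first $\lfloor\eta L\rfloor$ steps of a slab geodesic that makes $r_L$ a star. It meets $\gamma$ only at its starting point. It is also a geodesic of $Q$. Indeed, take a geodesic of $Q$ with the same endpoints. By (S1), its part after its last visit to $\gamma$ lies in the slab, and its part before that visit can be replaced by a segment of $\gamma$.

Along a subsequence, $\pi_L$ converges to a geodesic from $\Gamma(r)$, which starts along $\Gamma$ by Lemma 4(ii). Suppose that it heads towards $\Gamma(0)$, and let $(x,y)=(v_0,v_*)$. Choose $a<a'<r$ in $\mathcal R$ close enough to $r$. For large $L$, the path $\pi_L$ then contains a vertex $w\in W$.

Let $z$ be the vertex given by pinching. It lies on all geodesics from $w$ to $y$. Since $\gamma$ meets $W$, it also lies on $\gamma$, strictly before $\gamma(r_L)$. Hence $\gamma(r_L)$ lies on a geodesic from $w$ to $y$. The path that follows $\pi_L$ backwards from $w$, and then follows $\gamma$, is therefore such a geodesic. It must contain $z$, so $z\in\pi_L$, which is a contradiction. If the limit heads towards $\Gamma(\Delta)$, use $(x,y)=(v_*,v_0)$ and replace $r$ by $\Delta-r$. This proves the claim.

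Consequently $\mathbf P^L(M\ge2rL,\ \epsilon_L>\epsilon)$ stays bounded below for some $\epsilon>0$. By (3), the same event has $\mathbf P$-probability at least $L^{-2}/K$. By (8) and (3), for each sign, the $\mathbf P$-probability that our window has no $\pm$star within $\epsilon L$ of $rL$ is bounded below.

Given a large $w$, take $L=\lceil2w/\epsilon\rceil$. We obtain a window of length at most $Kw$ containing a fixed interval of $w$ integers, which is free of $\pm$stars with probability bounded below. Translate this window by Lemma 3 and enlarge it by Lemma 2(i). This gives the proposition with $j\ge K$ and $q=2j+1$. ∎

### 4.3. Counting exits from a geodesic

Fix an integer $u\ge1$, and call the intervals $[iu,(i+1)u)$, $i\ge0$, *blocks*. Given a vertex $o$, say that $r$ is an *exit of range $\ell$* if some geodesic of $Q$ starts at $\gamma(r)$, has no interior vertex on $\gamma$, and ends either at $o$ or at a vertex $\gamma(r')$ with $|r'-r|>\ell$.

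**Proposition 2.** *There are constants $\kappa\in(1/2,1)$ and $K$ with the following property. For all integers $u,H\ge1$ and all $\lambda\ge1$, there is a set $\mathcal B$ of labeled trees with*
$$\mathbf P(\mathcal B)\le4u^{-2}H^2e^{-\lambda}\tag{9}$$
*such that, if $\theta\notin\mathcal B$ and $o$ is any vertex, then among any $m$ consecutive blocks in $[0,Hu)$, at most $K\lambda m^\kappa$ contain an exit of range $u\sqrt m$.*

*Proof.* Fix a sign. For a window made of $q^k$ blocks, let $N$ be the number of its blocks that contain a star of that window. Put $\mu_k=\mathbf E[N^2]$.

Cut a window of $q^{k+1}$ blocks into $q$ windows of length $uq^k$, with counts $N_0,\dots,N_{q-1}$. These counts are independent by Lemma 3. Let $F$ be the event that the $j$-th piece contains a star of the large window, with $j$ as in Proposition 1. By Lemma 2(i),
$$N\le\sum_{i\ne j}N_i+N_j\mathbf 1_F .$$
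Expand the square. Each term has expectation at most $\mu_k$. If $uq^k\ge w_0$, one term is smaller:
$$\mathbf E[N_0N_j\mathbf 1_F]\le \mathbf E[N_0^2N_j^2]^{1/2}\,\mathbf P(F)^{1/2}\le\mu_k\sqrt{1-c_0}.$$
Thus $\mu_{k+1}\le(q^2-1+\sqrt{1-c_0})\mu_k$. Since $N\le q^k$ in any case, there is $\eta\in(0,1)$ such that, uniformly in $u$,
$$\mathbf E[N]\le\sqrt{\mu_k}\le Kq^{k(1-\eta)}.\tag{10}$$

Now let $J$ be a union of $m$ consecutive blocks. Choose $k$ with $q^k\le\sqrt m<q^{k+1}$, and put $w=uq^k$. At most $K\sqrt m$ of the windows $[iw,(i+1)w]$, $i\ge1$, meet $J$. Their variables $N/q^k$ are independent, lie in $[0,1]$, and have means at most $Km^{-\eta/2}$. The inequality $E[e^X]\le e^{2E[X]}$, valid for $X\in[0,1]$, shows that the sum of their counts is at most
$$\sqrt m\,\big(Km^{(1-\eta)/2}+\lambda\big)\le K\lambda m^\kappa,\qquad \kappa=1-\eta/2,$$
except with probability $e^{-\lambda}$.

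Let $\mathcal B$ be the set of trees for which this bound fails for some sign and some $J\subset[0,Hu)$, counting only the windows contained in $[1,M]$. Such a tree has $M\ge u$, and all the windows involved lie in $[u,\infty)$. So (9) follows from (8) and (3).

By Lemma 2(ii), an exit of range $u\sqrt m\ge w$ is a star of its window, unless that window contains the negative of the label of $o$. This exception concerns at most two windows. The points $r<w$ and $r>M-w$ are the only others not accounted for. Together they occupy at most $K\sqrt m$ blocks. ∎

We now convert this estimate into chains. A *$u$-chain* is defined like a chain, except that each condition $d_C=0$ is replaced by the condition $d_{gr}<u$ on the corresponding vertices. A $1$-chain is thus a chain. From now on,
$$\beta=\kappa(2-\kappa)<1 .$$

**Proposition 3.** *Let $\theta\notin\mathcal B$, with $M+1<Hu$. Let $\theta'$ be a labeled tree encoding the same quadrangulation, with distinguished vertex $o$. Any two vertices $x,y\ne o$ of $\gamma$ are joined by a $u$-chain for $\theta'$ with cost at most $d_{gr}(x,y)$ and at most $K\lambda^2(1+d_{gr}(x,y)/u)^\beta$ links.*

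*Proof.* If $o$ lies on $\gamma$ between $x$ and $y$, a single link suffices by (4). Assume that it does not. Let $m$ be the number of blocks meeting the segment from $x$ to $y$. On this segment, $f(r)=d_{gr}(\gamma(r),o)$ changes by $\pm1$ at each step.

If $r$ is an interior local minimum of $f$, a geodesic from $\gamma(r)$ to $o$ cannot meet $\gamma$ again, so $r$ is an exit of every range. Minima and maxima alternate. Hence at most $m_1=K\lambda m^\kappa$ blocks contain a local extremum or an endpoint of the segment. In particular, at most $m_1$ of the maximal intervals of monotonicity are not contained in a single block.

Consider a maximal interval of monotonicity, of length $\ell$. Let $e$ be the endpoint at which $f$ is smaller, and start at the other endpoint. At the current point $r\ne e$, the edge of $\gamma$ leading towards $e$ is the first edge of a simple geodesic of $\theta'$. Let $\gamma(r')$ be the last visit of that simple geodesic to $\gamma$ during its first $|r-e|$ steps. Then $r'\ne r$ lies between $r$ and $e$, and one link of cost $|r-r'|$ joins $\gamma(r)$ to $\gamma(r')$. Repeat from $r'$ until $e$ is reached.

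If $r'\ne e$, follow the simple geodesic beyond $\gamma(r')$ until it reaches $\gamma$ or $o$. This shows that $r'$ is an exit of range $|r'-e|$. Apply Proposition 2 to each region $2^iu\le|r'-e|<2^{i+1}u$, $i\ge1$. It follows that the points $r'$ occupy at most $K\lambda(1+\ell/u)^\kappa$ blocks.

Doing this on every interval of monotonicity gives a chain of cost $d_{gr}(x,y)$. By concavity, the number of blocks containing an endpoint of a link is at most
$$m_1+K\lambda\,\big(m_1+m_1^{1-\kappa}m^\kappa\big)\le K\lambda^2m^\beta .$$
Discard the links whose two endpoints lie in the same block. What remains is the required $u$-chain, after adding a trivial link if nothing remains. ∎

### 4.4. Proof of Theorem 4

We need a crude estimate at small scales. A *unit interval* is an interval $[i,i+1]$ with $i\in\mathbb Z$.

**Lemma 6.** *In the Brownian coding of duration $2n$, with high probability, any two times with $D(s,t)\le2$ or $d_\zeta(s,t)\le1$ are joined by a chain with cost at most $\Lambda$ and at most $\Lambda$ links.*

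*Proof.* We first show that every ball of radius $3$, for $D$ or for $d_\zeta$, meets at most $\Lambda$ unit intervals.

Let $R$ be a large integer, and explore the contour step by step under $\mathbf P$. Fix an integer $l\in[-n,0]$. From any time with label at most $l+R$, the next $2R^5+2$ steps reach a label smaller than $l$ with conditional probability at least $R^{-2}/K$. This follows from (3), applied to the subtree of a new child. Hence the probability that $\min V=l$ and that more than $KR^7\log n$ times have label at most $l+R$ is at most an arbitrarily large negative power of $n$.

Similarly, from any height at most $R$, the exploration ends within $R^2$ steps with probability bounded below. Conditioning on $|\theta|=n$ costs only a power of $n$. Thus, with high probability under $\mathbf P_n$,
$$\#\{i:V(i)\le\min V+R\}+\#\{i:C(i)\le R\}\le KR^7\log n .$$

By Theorem 3, if $R$ is a power of $\log n$, the sets $\{Z\le\min Z+R\}$ and $\{\zeta\le R\}$ have Lebesgue measure at most $\Lambda$ with high probability. By Theorem 2(b) and the invariance of the Brownian tree under re-rooting, the same holds for both balls of radius $R$ around a uniform time. By (6), unit intervals have diameter at most $K\log n$ for both distances. The assertion about all balls of radius $3$ follows, at the price of a factor $2n$ in the probability of failure.

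Suppose that $d_\zeta(s,t)\le1$. The tree geodesic from $s$ to $t$ is connected and is covered by the images of at most $\Lambda$ unit intervals. We can therefore go from $s$ to $t$ using at most one link inside each of them.

Suppose that $D(s,t)\le2$, and take a chain of cost at most $3$. Its times lie in at most $\Lambda$ unit intervals. Erase loops: going along the chain, replace the portion between the current link and the last link starting in the same unit interval by a single link inside that interval.

In both cases, each new link costs at most $K\log n$ by (6). ∎

*Proof of Theorem 4.* (i) Take $u=1$, $H=n+2$ and $\lambda=K\log n$. By (3) and (9), $\mathbf P_n(\mathcal B)$ is at most an arbitrarily large negative power of $n$. The law of $(Q_n,v_*)$ is unchanged if the root edge and the distinguished vertex are resampled uniformly. So with high probability, none of the $O(n^2)$ possible choices gives a tree in $\mathcal B$.

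Given $i$ and $j$, choose the edge drawn from time $i$ as root edge and $v_j$ as distinguished vertex. The corresponding geodesic $\gamma$ begins with that edge, so it contains $v_i$ and $v_j$. Apply Proposition 3, with the original tree as $\theta'$.

(ii) By scaling we may take $\sigma=2n$. Fix $n$, put $H=n$ and $\lambda=K\log n$, and let $u$ be large. By (3),
$$\mathbf P(nu^4\le|\theta|\le2nu^4)\ge n^{-1/2}u^{-2}/K .$$
By (9), there is thus an integer $n'\in[nu^4,2nu^4]$ with $\mathbf P_{n'}(\mathcal B)\le Kn^{5/2}e^{-\lambda}$. This bound does not depend on $u$.

Sample $\theta'$ from $\mathbf P_{n'}$, together with two independent uniform times $s,t$. Re-encode the quadrangulation using the edge drawn from $\lfloor s\rfloor$ and the vertex $\langle t\rangle$. Since $\langle t\rangle$ is uniform among $n'$ of the $n'+2$ vertices, the law of the new tree is at most $3\mathbf P_{n'}$. Apply Proposition 3 and let $u\to\infty$, using Theorem 1 with $\sigma=2n$.

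Distances are multiplied by $(n/n')^{1/4}$, which lies between $2^{-1/4}/u$ and $1/u$. The condition $M+1<Hu$ holds for large $u$ when $D(s,t)<n/2$, which has high probability by (6). The number of links stays bounded, so their times converge along a subsequence. Hence, with high probability for two uniform times $s,t$ of the Brownian coding, there are $k\le\Lambda(1+D(s,t))^\beta$ pairs $(s_i,t_i)$ such that
$$\sum_i d_Z(s_i,t_i)\le D(s,t),\qquad \max\{D(s,s_1),\ D(t_1,s_2),\ \dots,\ D(t_k,t)\}\le1 .$$

By Markov's inequality, with high probability the pairs $(s,t)$ for which this fails have Lebesgue measure less than $1$. Every product of two unit intervals then contains a good pair. Fill the $k+1$ gaps using Lemma 6, and reach arbitrary endpoints with two more links, controlled by (6). This proves the first assertion. For the second, cut a tree geodesic into pieces of length at most $1$ and apply Lemma 6. ∎

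## 5. Distances in finite and infinite quadrangulations

Throughout this section we use the couplings of Theorem 3, and we write
$$d(s,t)=d_{gr}(\langle s\rangle,\langle t\rangle).$$

**Theorem 5.** *Couple $Q_n$ with the Brownian map of duration $2n$. With high probability, for all times $s,t$,*
$$|d(s,t)-D(s,t)|\le\Lambda\,\big(1+d(s,t)\wedge D(s,t)\big)^\beta,\tag{11}$$
$$|d_{gr}(\langle t\rangle,v_*)-D(\mathbf p(t),x_*)|\le K(\log n)^2 .\tag{12}$$

*Proof.* The bound (12) follows from (4), Theorem 2(b) and Theorem 3.

By Theorem 3, both $|d_V-d_Z|$ and $|d_C-d_\zeta|$ are at most $\Lambda$. So (5) gives $d(s,t)\le d_Z(s,t)+\Lambda$ for all $s,t$, and $d(s,t)\le\Lambda$ when $d_\zeta(s,t)=0$. Summing along the chain of Theorem 4(ii), we get
$$d\le D+\Lambda(1+D)^\beta .$$

Conversely, $D(i,j)\le d_V(i,j)+\Lambda$ for all integers $i,j$. By the last assertion of Theorem 4, $D(i,j)\le\Lambda$ when $d_C(i,j)=0$. Summing along the chain of Theorem 4(i), and using (6) at its two ends, we get
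$$D\le d+\Lambda(1+d)^\beta .$$
These two inequalities give (11). ∎

**Corollary 1.** *Let $0<\delta<(1-\beta)/4$. Equip $Q_n$ with the distance $(9/8n)^{1/4}d_{gr}$ and the uniform probability measure on its vertices. It can be coupled with the standard Brownian map so that, with high probability, their Gromov–Hausdorff–Prokhorov distance is at most $Kn^{-\delta}$.*

*Proof.* Consider the correspondence formed by the pairs $(\langle t\rangle,\mathbf p(t))$ and the pair $(v_*,x_*)$. By (6), the diameter for $D$ is at most $\Lambda n^{1/4}$. After rescaling, the distortion is therefore at most $\Lambda n^{-(1-\beta)/4}$. A uniform time $t$ couples the two probability measures on this correspondence, up to a mass $2/(n+2)$. The result follows from the description of the Gromov–Hausdorff–Prokhorov distance by correspondences [16]. ∎

*Remark.* The rate cannot be faster than $n^{-1/4}$, because graph distances are integers while the Brownian map is a geodesic space.

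**Theorem 6.** *Couple $Q_\infty$ with the Brownian plane. There are a constant $c$ and an almost surely finite variable $\xi$ such that (1) holds for every $R\ge2$ and all times $s,t$ satisfying*
$$d(0,s)\wedge D(0,s)\le R,\qquad d(0,t)\wedge D(0,t)\le R .$$

*Proof.* Let $N$ be a power of two. Here $\Lambda$ stands for $K(\log N)^c$. We call an event *negligible* if its probability is $O(N^{-\epsilon})$ for some $\epsilon>0$. Almost surely, a negligible event occurs for only finitely many $N$. We will transfer Theorem 4 to the infinite codings by truncating them.

For $H>0$, let $t_-<0<t_+$ be the extreme times at which the height equals $H$. Restricting a coding to $[t_-,t_+]$ and identifying the endpoints gives a coding on a circle.

In the discrete case take $H=N$. The truncated tree consists of $N$ spine edges and $2(N+1)$ Galton–Watson trees. It equals a given plane tree with $n$ edges, marked at a given contour time of height $N$, with probability $4^{-n-1}$. The law of the truncated labeled tree is therefore at most $|\theta|\,\mathbf P(\mathrm d\theta)$.

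In the Brownian case take $H$ independent and uniform on $[N,2N]$. By Bismut's decomposition and Williams' time reversal [20], the law of the truncated height function is at most $K\sigma\,\mathbf n(\mathrm de)$, where $\mathbf n$ is the Itô measure. Given this function, the labels are those of a Brownian coding.

Outside a negligible event, $[-N,N]\subset[t_-,t_+]\subset[-N^3,N^3]$ in both cases. The densities above are then polynomial in $N$. So, outside a negligible event, the truncated codings satisfy the conclusions of Theorem 4.

We next compare them with the infinite codings. Outside a negligible event, the following hold in both models.

- On $[-N,N]$, heights are smaller than $N^{0.6}$ and labels are at most $N^{0.3}$ in absolute value. This follows from (6) and the estimates in the proof of Theorem 3.
- Some point of the spine with height in $[N^{0.6},N]$ has label at most $-N^{0.4}$. Indeed, the spine labels form a random walk or a Brownian motion.

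Let $b_-<0<b_+$ be the times closest to $0$ at which that point is visited. Then $[-N,N]\subset(b_-,b_+)\subset[t_-,t_+]$, and no time of $(b_-,b_+)$ is identified in the tree with a time outside it.

Consider a chain of cost at most $N^{0.35}$ that starts in $[-N,N]$. On the arcs that realize the maxima in (2) for its links, all labels exceed $-N^{0.4}$. The chain and these arcs therefore stay in $(b_-,b_+)$. Thus the truncated and infinite codings have the same such chains, with the same costs. The same argument applies to paths of length at most $N^{0.35}$ in the two quadrangulations.

Distances between times of $[-N,N]$ are at most $4N^{0.3}+2$. They consequently agree in the truncated and infinite models, and the chains given by Theorem 4 are chains for the infinite codings, with times in $[-N^3,N^3]$. On $(b_-,b_+)$, tree distances also agree. The inequality $D\le\Lambda(1+d_\zeta)$ transfers whenever $d_\zeta\le\Lambda$ and the labels are at least $-3N^{0.35}$, by the same confinement argument. These are the only pairs for which it is needed.

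Using Theorem 3(ii) on $[-N^3,N^3]$, the proof of Theorem 5 now gives (11) for all $s,t\in[-N,N]$, almost surely for all large $N$. Finally, the confinement argument shows that $d(0,t)\wedge D(0,t)\ge N^{0.35}$ when $|t|>N^3$. All the times in the statement thus lie in $[-R^9,R^9]$ for large $R$. Choosing $\xi$ large enough covers the remaining values of $R$. ∎

Since the two parametrizations preserve volume, we can also compare the volumes of balls. Write $B_{gr}$ and $B_D$ for closed balls in $Q_\infty$ and in the Brownian plane.

**Corollary 2.** *Almost surely there is a finite $\xi'$ such that, for all $R\ge2$, all $r\in[1,R]$ and all $t$ with $D(0,t)\le R$,*
$$\mathrm{Vol}\,B_D(\mathbf p(t),r-\epsilon)\ \le\ \#B_{gr}(\langle t\rangle,r)\ \le\ \mathrm{Vol}\,B_D(\mathbf p(t),r+\epsilon)+1,$$
*where $\epsilon=\xi'(\log R)^cr^\beta$.*

*Proof.* The image of one half of Lebesgue measure under $s\mapsto\langle s\rangle$ is the counting measure on the vertices other than $v_0$. By Theorem 6, the set $\{s:d(s,t)\le r\}$ contains $\{s:D(s,t)\le r-\epsilon\}$ and is contained in $\{s:D(s,t)\le r+\epsilon\}$. ∎

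The case $t=0$, $r=R$ is an almost sure and quantitative form of the limit theorem for ball volumes in [14].

We end with a comment on the exponent. The constant $c_0$ in Proposition 1 comes from a compactness argument, so our $\beta$ is not explicit. By (12), a polylogarithmic error can be achieved for the distances to one point. We do not know whether some coupling achieves it for all pairs.
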